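\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\vol{\operatorname{vol}}
\newcommand\loss{\operatorname{loss}}
\newcommand\rk{\operatorname{rk}}
\newcommand\df{\mathfrak d}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cJ{\mathcal J}
\newcommand\one{\mathbf 1}

\begin{document}

\title{Lattice width and almost maximal hypersurfaces in toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bertrand proved that the multiples of a fixed lattice polytope are the Newton polytopes of an asymptotically maximal family of real hypersurfaces. We show that no dilation is needed. Every lattice polytope of lattice width $w$ is the Newton polytope of a real hypersurface which attains the Smith--Thom bound up to a factor $1-C/w$, where $C$ depends only on the dimension. The same holds for complete intersections. In dimension five the error cannot be made smaller than a constant times $w^{-3/2}$, and there are polytopes none of whose multiples carries a maximal hypersurface. A similar uniform estimate holds on every nonsingular projective variety with a real point, the width being replaced by a Seshadri constant. In that generality the order of the error is optimal.
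\end{abstract}

\maketitle

\section{Introduction}

Harnack's theorem bounds the number of components of a real plane curve in terms of its degree, and says that the bound is reached in every degree. The first half of this statement extends to all dimensions. Write $b_*$ for the sum of the Betti numbers with coefficients in $\ZZ_2$. By the Smith--Thom inequality, the \emph{deficiency}
$$\df(Y)=b_*(Y)-b_*(\RR Y)$$
of a real projective variety $Y$ is nonnegative. The variety is \emph{maximal} if $\df(Y)=0$, and a sequence $Y_m$ is \emph{asymptotically maximal} if $\df(Y_m)/b_*(Y_m)$ tends to $0$.

Itenberg and Viro \cite{IV} constructed asymptotically maximal hypersurfaces in projective spaces. Bertrand \cite[Theorems 1.3 and 1.6]{Ber} did the same, for hypersurfaces and complete intersections, in the toric variety $X_\Delta$ of any lattice polytope $\Delta$, the Newton polytopes being growing multiples of $\Delta$. Gayet and Welschinger \cite[Theorem 5]{GW} treated curves on surfaces with a real point. In arbitrary dimension Ancona \cite{Anc} obtained Betti numbers of the maximal order of growth. For individual Betti numbers see \cite{Arn,Bih,RS}.

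These existence theorems concern the multiples of one polytope or one line bundle. Bertrand's construction starts from an integer $l$ such that $l\Delta$ has a convex primitive triangulation. It bounds the relative deficiency for $\lambda\Delta$ by a quantity of order $l/\lambda$, and gives no information on $\Delta$ itself. Some hypothesis on $\Delta$ is unavoidable, since there are tetrahedra of arbitrarily large volume whose real surfaces have bounded Betti numbers \cite[Section 4]{Ber}. We first observe, using an example of Hower \cite{How}, that dilation does not always restore maximality. By a \emph{polytope} we mean a convex polytope of full dimension with integer vertices.

\begin{proposition}\label{nomultiple}
For every $d\ge20$ there is a $d$-dimensional polytope $\Delta$ such that, for all $\lambda\ge1$, no real hypersurface of $X_\Delta$ with Newton polytope $\lambda\Delta$ is maximal.
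\end{proposition}

So we ask how close to maximality one can come with a given Newton polytope. The \emph{lattice width} $w(\Delta)$ is the least length of the image of $\Delta$ under a nonzero integer linear form. Our main result says that it controls the relative deficiency.

\begin{theorem}\label{main}
For every $d$ there is a constant $C$ such that every $d$-dimensional polytope $\Delta$ is the Newton polytope of a nondegenerate real hypersurface $Z\subset X_\Delta$ with
$$\df(Z)\le \frac{C}{w(\Delta)}\,b_*(Z).$$
In particular, every sequence of $d$-dimensional polytopes whose lattice widths tend to infinity carries an asymptotically maximal family of hypersurfaces.
\end{theorem}

The polytopes of the sequence may be unrelated to each other. As $w(\lambda\Delta)\ge\lambda$, Bertrand's theorem is a special case, and it holds with an error $C/\lambda$ independent of $\Delta$. The next statement shows that a large but bounded width does not suffice, and that the error cannot decay faster than a power of the width.

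\begin{proposition}\label{threehalves}
There is $c>0$ with the following property. For every large even $N$ there are $5$-dimensional polytopes $\Delta$ of arbitrarily large volume, with $N\le w(\Delta)\le4N$, such that every nondegenerate real hypersurface $Z\subset X_\Delta$ with Newton polytope $\Delta$ satisfies $\df(Z)\ge c\,w(\Delta)^{-3/2}\,b_*(Z)$.
\end{proposition}

Theorem~\ref{main} is the case $k=1$ of a result on complete intersections. Let $\Vol=d!\vol$ be the lattice volume. For $\lambda=(\lambda_1,\dots,\lambda_k)$ put
$$\Lambda_m(\lambda)=\sum_{\substack{i_1+\dots+i_k=m\\ i_1,\dots,i_k\ge1}}\lambda_1^{i_1}\cdots\lambda_k^{i_k},\qquad \Lambda=\Lambda_d(\lambda).$$

\begin{theorem}\label{mainci}
For every $d$ there is a constant $C$ with the following property. Let $\Delta$ be a $d$-dimensional polytope, let $1\le k\le d$, let $\lambda_1,\dots,\lambda_k$ be positive integers, and put $W=w(\Delta)\min_j\lambda_j$. Then there is a nondegenerate real complete intersection $Y\subset X_\Delta$ with Newton polytopes $\lambda_1\Delta,\dots,\lambda_k\Delta$ such that
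$$\Bigl(1-\frac CW\Bigr)\Lambda\Vol(\Delta)\le b_*(\RR Y)\le b_*(Y)\le\Bigl(1+\frac CW\Bigr)\Lambda\Vol(\Delta).$$
The first inequality also holds with $Y\cap\RR_{>0}^d$ in place of $\RR Y$.
\end{theorem}

For $k=d$ this gives systems with prescribed Newton polytope in which all solutions but a fraction $C/W$ are positive. For $d\ge2$ the order $1/W$ in the first inequality is optimal, because a nonsingular hypersurface of degree $m$ in $\PP^d$ has $b_*=m^d-(d+1)m^{d-1}+O(m^{d-2})$.

The proof works for arbitrary convex bodies, and hence for Newton--Okounkov bodies. Recall that the Seshadri constant $\varepsilon(L,x)$ of an ample line bundle $L$ at a point $x$ is the supremum of the $t$ such that $\pi^*L-tE$ is ample, where $\pi$ is the blow-up of $x$ and $E$ its exceptional divisor.

\begin{theorem}\label{general}
For every $d\ge2$ there is a constant $C$ with the following property. Let $X$ be a nonsingular connected real projective variety of dimension $d$, let $x\in\RR X$, and let $L$ be an ample real line bundle with $\varepsilon(L,x)>C$. Then
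$$b_*(\RR Z)\ge\Bigl(1-\frac{C}{\varepsilon(L,x)}\Bigr)L^d$$
for all $Z$ in a nonempty open set of real members of $|K_X+L|$.
\end{theorem}

For a fixed $X$ and the multiples $mA$ of a fixed ample real line bundle, this gives deficiency $O(m^{d-1})$; compare the question in the introduction of \cite{Anc}. That order cannot be improved.

\begin{proposition}\label{sharp}
For every $d\ge2$ there are $X$ and $A$ as above such that, for large $m$, the least deficiency of a nonsingular real member of $|mA|$ lies between two positive constant multiples of $m^{d-1}$.
\end{proposition}

The varieties of Proposition~\ref{sharp} are not toric. We do not determine the best exponent of $w(\Delta)$ in Theorem~\ref{main}: in dimension five it lies between $1$ and $3/2$. Nor do we decide whether all nonsingular projective toric varieties contain maximal hypersurfaces of large degree.

\medskip
{\bf Organization of the paper.} Section~\ref{prelim} collects the facts we need on cycles and Betti numbers. Theorems~\ref{main} and~\ref{mainci} are proved in Section~\ref{almost}. Instead of triangulating the polytope, we change its shape by volume preserving operations which come from non-toric degenerations. The new shape can be filled with large simplices, leaving a remainder to which the argument applies again. Section~\ref{without} contains the proofs of Propositions~\ref{nomultiple} and~\ref{threehalves}, and Section~\ref{arbitrary} those of Theorem~\ref{general} and Proposition~\ref{sharp}.

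\section{Preliminaries}\label{prelim}

Homology and cohomology have coefficients in $\ZZ_2$. Unless otherwise stated, $C,C_0,C_1,\dots$ are positive constants depending only on $d$, and $C$ may change from line to line.

\subsection{Toric varieties and convex bodies}
The variety $X_\Delta$ carries its standard real structure. It is the union of the torus orbits $O_F$ indexed by the faces $F$ of $\Delta$. Laurent polynomials with Newton polytopes $\lambda_1\Delta,\dots,\lambda_k\Delta$ are sections of ample line bundles on $X_\Delta$. Their common zero set is \emph{nondegenerate} if their restrictions to each orbit vanish transversally. This holds for generic coefficients. By Thom's isotopy lemma, a small real perturbation of a nondegenerate $Y$ changes neither $b_*(Y)$ nor $b_*(\RR Y)$. The volume $\Vol(F)$ of a face is normalized by the lattice of its affine span.

A \emph{body} is a bounded open convex subset of $\RR^d$. It is \emph{polyhedral} if it is defined by finitely many affine inequalities with real coefficients. The lattice width of a nonempty body $K$ is defined as for polytopes. If $K$ lies in a translate of $(0,t)^d$, then
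\begin{equation}\label{cube}
\vol(K)\le w(K)\,t^{d-1}.
\end{equation}
Indeed, a form realizing the width is nonzero on some basis vector $e_i$, so the chords parallel to $e_i$ have length at most $w(K)$.

\begin{lemma}\label{box}
After a transformation in $GL_d(\ZZ)$, every nonempty body $K$ lies in a translate of a box $\prod(0,s_i)$ such that $s_1\ge w(K)$, the ratios $s_{i+1}/s_i$ are integers, and $s_1\cdots s_d\le C_1\vol(K)$.
\end{lemma}

\begin{proof}
By John's theorem $K$ lies in an ellipsoid of volume at most $d^d\vol(K)$. The width of this ellipsoid is a Euclidean norm on linear forms, for which the covolume of the dual lattice is proportional to the volume of the ellipsoid. By Hermite's inequality the dual lattice has a basis whose norms have product at most $C\vol(K)$. Order these norms increasingly, and round each one up to the first one times a power of $2$.
\end{proof}

\subsection{Persistent cycles}
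For a manifold $M$ without boundary, let $\rho(M)$ be the rank of the map from $H_*(M)$ to the Borel--Moore homology $H_*^{BM}(M)$. This is the rank of the intersection form of $M$. It will play the part of the number of narrow cycles in \cite{Ber,IV}. If $\rho(M)$ is finite, then $\rho(M')=\rho(M)$ for some relatively compact open $M'\subset M$, since finitely many compact cycles realize the rank.

If $f$ is a smooth map from an open subset of $\RR_{>0}^d$ to $\RR^k$, let $V(f)$ be the manifold of the zeros of $f$ at which $df$ has rank $k$.

\begin{lemma}\label{rank}
{\rm(1)} Let $M_1,\dots,M_s$ be manifolds which are disjoint open subsets of $M$. If $M$ is a compact semialgebraic set, then $\sum\rho(M_i)\le b_*(M)$. If $M$ is a manifold, then $\sum\rho(M_i)\le\rho(M)\le b_*(M)$.

{\rm(2)} Let $f$ be a $k$-tuple of real Laurent polynomials. There is a relatively compact open set $U\subset\RR_{>0}^d$ such that $\rho(V(g))\ge\rho(V(f))$ for every smooth $g:U\to\RR^k$ which is sufficiently $C^1$-close to $f$.
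\end{lemma}

\begin{proof}
For (1), the composition
$\bigoplus H_*(M_i)\to H_*(M)\to H^{BM}_*(M)\to\bigoplus H_*^{BM}(M_i)$
is diagonal. For (2), the manifold $V(f)$ is semialgebraic, so its rank is finite and is attained on a relatively compact open subset $M'$. Let $U$ be a neighborhood of the closure of $M'$. By the implicit function theorem in a tubular neighborhood, $V(g)$ has an open subset which is a graph over $M'$. Now apply (1).
\end{proof}

\subsection{Estimates for the Betti numbers}
We use the following Lefschetz theorem \cite[Part II, 1.2]{GM}. If $M$ is a nonsingular connected complex variety with a quasi-finite morphism to a projective space, and $M'$ is the preimage of a generic hyperplane, then $H_i(M')\to H_i(M)$ is an isomorphism for $i<\dim M-1$.

\begin{lemma}\label{betti}
In the notation of Theorem~\ref{mainci}, a generic complete intersection $Y$ with Newton polytopes $\lambda_j\Delta$ satisfies $b_*(Y)\le(1+C/W)\Lambda\Vol(\Delta)$.
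\end{lemma}

\begin{proof}
Let $F$ be a face of dimension $m$, and put $Y_F=Y\cap O_F$. It is empty if $m<k$. Otherwise it is nonsingular and affine of dimension $m-k$, and $|\chi(Y_F)|=\Lambda_m(\lambda)\Vol(F)$ by Khovanskii's formula \cite{Kho}. Its Betti numbers vanish above degree $m-k$, and agree with those of $O_F$ below that degree by the Lefschetz theorem. So $b_*(Y_F)\le\Lambda_m(\lambda)\Vol(F)+2^{m+1}$. Poincar\'e duality and the exact sequences of cohomology with compact supports give $b_*(Y)\le\sum_Fb_*(Y_F)$.

The centroid of a $d$-dimensional convex body divides each width in a ratio between $1/d$ and $d$. Hence the centroid of $\Delta$ is at lattice distance at least $w(\Delta)/(d+1)$ from every facet. Decomposing $\Delta$ into pyramids, we see that the lattice volumes of the facets add up to at most $(d+1)\Vol(\Delta)/w(\Delta)$. Repeating this in the faces, whose widths are at least $1$, we get
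$$\sum_{F\ne\Delta}\Vol(F)\le C\Vol(\Delta)/w(\Delta).$$
Each term of this sum is at least $1$. Moreover $1$ and the numbers $\Lambda_m(\lambda)$ with $m<d$ are at most $\Lambda/\min_j\lambda_j$. The lemma follows.
\end{proof}

The only construction we borrow is the following one. A proof is given in \cite[Theorem 6.2]{Ber}; see also \cite{IV}.

\begin{theorem}[Itenberg and Viro]\label{IVthm}
If $k\le d$ and $m_1,\dots,m_k\ge d+1$, there is a nonsingular real complete intersection $Y\subset\PP^d$ of multidegree $(m_1,\dots,m_k)$ with
$$b_*(\RR Y)\ge\sum_{\substack{i_1+\dots+i_k=d\\ i_1,\dots,i_k\ge1}}\ \prod_{j=1}^k(m_j-2)(m_j-3)\cdots(m_j-i_j-1).$$
\end{theorem}

\section{Almost maximal hypersurfaces and complete intersections}\label{almost}

Fix $1\le k\le d$ and real numbers $\lambda_1,\dots,\lambda_k\ge1$. No constant below depends on them. A tuple $f=(f_1,\dots,f_k)$ of real Laurent polynomials in $z_1,\dots,z_d$ is \emph{supported in} a body $K$ if all the exponents of $f_j$ lie in $\lambda_jK$. Let $\beta(K)$ be the maximum of $\rho(V(f))$ over these tuples. It is finite by semialgebraic triviality. Put
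$$\loss(K)=\Vol(K)-\beta(K)/\Lambda .$$
The function $\beta$ is nondecreasing under inclusion. It is invariant under $GL_d(\ZZ)$, because monomial changes of variables are diffeomorphisms of $\RR_{>0}^d$. Our goal is the following statement.

\begin{theorem}\label{convex}
Every nonempty body $K$ satisfies $\loss(K)\le C\Vol(K)/w(K)$.
\end{theorem}

\subsection{Auxiliary statements}
We need three properties of the loss. Let $T$ be the interior of the standard simplex with vertices $0,e_1,\dots,e_d$.

\begin{lemma}\label{simplex}
For all $p\in\RR^d$ and $t>0$ we have $\loss(p+tT)\le C_0t^{d-1}$.
\end{lemma}

\begin{proof}
The loss is at most $t^d$, so we may assume $t\ge2d+2$. Put $m_j=\lceil\lambda_jt\rceil-d-1$ and $\one=(1,\dots,1)$. Then $\lambda_j(p+tT)$ contains the closed simplex $m_j\overline T$ translated by the integer vector $q_j=\lfloor\lambda_jp\rfloor+\one$. Since $m_j-d-1\ge\lambda_j(t-2d-2)$, Theorem~\ref{IVthm} gives $Y$ with $b_*(\RR Y)\ge\Lambda(t-2d-2)^d$.

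Let $H$ be a generic real hyperplane, and put $b=b_*(\RR Y\cap H)$ and $M=\RR Y\setminus H$. If $k=d$ then $b=0$. Otherwise, the Smith--Thom inequality and Lemma~\ref{betti} for $\PP^{d-1}$ give $b\le C\Lambda_{d-1}(m_1,\dots,m_k)\le C\Lambda t^{d-1}$. The cokernel of $H_*(M)\to H_*(\RR Y)$ and the kernel of $H_*(\RR Y)\to H^{BM}_*(M)$ both have dimension at most $b$. Thus $\rho(M)\ge\Lambda(t^d-Ct^{d-1})$.

Now $M\subset\RR^d$ is defined by polynomials of degrees at most $m_j$. After a translation of the variables, its rank is attained in $\RR_{>0}^d$. It remains to multiply the $j$-th polynomial by $z^{q_j}$.
\end{proof}

The second property is a simple case of Viro's patchworking \cite{Vir}. Polynomials with disjoint supports are glued for a similar purpose in \cite{Ber,Bih}.

\begin{lemma}\label{cut}
If an affine hyperplane cuts $K$ into the bodies $K_-$ and $K_+$, then $\loss(K)\le\loss(K_-)+\loss(K_+)$.
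\end{lemma}

\begin{proof}
Write $K_\pm=\{x\in K:\pm(\langle\xi,x\rangle+c)>0\}$ with $\xi\ne0$, and let $f^\pm$ realize $\beta(K_\pm)$. For $t>0$ put $t^\xi z=(t^{\xi_1}z_1,\dots,t^{\xi_d}z_d)$ and
$$f_{t,j}(z)=f_j^-(z)+t^{\lambda_jc}f_j^+(t^\xi z).$$
The tuple $f_t$ is supported in $K$. As $t\to0$, we have $f_{t,j}\to f_j^-$ and $t^{-\lambda_jc}f_{t,j}(t^{-\xi}z)\to f_j^+(z)$. Let $U_\pm$ be the open sets that Lemma~\ref{rank}(2) attaches to $f^\pm$. For small $t$ the sets $U_-$ and $t^{-\xi}U_+$ are disjoint, so Lemma~\ref{rank} gives $\rho(V(f_t))\ge\beta(K_-)+\beta(K_+)$.
\end{proof}

Let $u\in\ZZ^d$, and let $\varphi$ be an integer linear form with $\varphi(u)=1$. To \emph{shake} $K$ along $u$ onto $\{\varphi=0\}$ is to slide every chord of $K$ parallel to $u$ along its line, until it has one end on $\{\varphi=0\}$ and lies in $\{\varphi>0\}$. The length of the chord is a concave function of the line, so the result is a body of the same volume. It is polyhedral if $K$ is. This operation goes back to Blaschke; see \cite{CCG}. Its effect on sets of monomials is the compression familiar from generic initial ideals.

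\begin{lemma}\label{shake}
If $K'$ is obtained by shaking $K$, then $\loss(K)\le\loss(K')$.
\end{lemma}

\begin{proof}
We may assume that $u=e_1$ and $\varphi=x_1$. Write $z=(z_1,z')$. Let $v\in\ZZ^{d-1}$, and suppose that the chord of $\lambda_jK$ over $v$ has length $l>0$. Put $n=\lceil l\rceil-1$. This chord contains $n$ consecutive integers $p,\dots,p+n-1$, and the integers in the corresponding chord $(0,l)$ of $\lambda_jK'$ are $1,\dots,n$. For $1\le i\le n$ the polynomial
$$t^{1-i}z_1^{p}(z_1-1)^{i-1}z'^{\,v}$$
has its exponents in $\lambda_jK$. After the substitution $z_1\mapsto1+tz_1$ it tends to $z_1^{i-1}z'^{\,v}$ as $t\to0^+$. So for every $f$ supported in $K'$ there are $g_t$ supported in $K$ such that $g_t(1+tz_1,z')\to f(z)/z_1$, in $C^1$ on compact subsets of $\RR_{>0}^d$. The substitution is an open embedding of $\RR_{>0}^d$ into itself, and $V(f/z_1)=V(f)$. Lemma~\ref{rank} gives $\beta(K)\ge\beta(K')$.
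\end{proof}

For $r>0$ let $E(r)$ be the supremum of the losses of the bodies, the empty one included, which lie in a translate of $(0,r)^d$. Then $0\le E(r)\le d!\,r^d$. In the next two subsections $d\ge2$, and a prime on a point denotes the omission of its \emph{second} coordinate.

\subsection{Shaking a body under a Lipschitz graph}
Let $K$ be a nonempty polyhedral body placed as in Lemma~\ref{box}. We use the coordinates $y_i=x_i/s_i$, in which $K$ has volume at least $1/C_1$. Put $C_2=C_1d^{d-1}$.

\begin{lemma}\label{graph}
Let $n\ge2dC_2$ be an integer. A sequence of shakings transforms $K$ into a body
$$K'=\{y\in\RR_{>0}^d:\ y_2<g(y')\},$$
where $g$ is concave and $A$-Lipschitz on $\RR^{d-1}$, with $g(0)\ge1/A$, and $A$ depends only on $d$ and $n$. The base $B=\{y'\in\RR_{>0}^{d-1}:g(y')>0\}$ lies in $(0,d/n)\times(0,d)^{d-2}$.
\end{lemma}

\begin{proof}
First shake along $e_i$ onto $\{y_i=0\}$ for $i=1,\dots,d$. After the $i$-th step, the body is stable under replacing $y_i$ by a smaller positive number. The later steps preserve this property, since chords can only grow when $y_i$ decreases. We obtain a body inside $(0,1)^d$ of the form
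$$K(\cN)=\{y\in\RR_{>0}^d:\langle a,y\rangle<1\text{ for all }a\in\cN\},$$
where $\cN\subset\RR_{\ge0}^d$ is finite.

For $i<j$ and a positive integer $m$, let $S_{ij}^m$ be the shaking onto $\{y_i=0\}$ along the direction $e_i-me_j$ of the $y$-space. It is allowed, because in the $x$-space this is the direction of the integer vector $e_i-m(s_j/s_i)e_j$. We claim that it transforms $K(\cN)$ into $K(\cN')$, where every element of $\cN'$ is of one of the following types:
\begin{enumerate}
\item an element $a\in\cN$ with $a_i\ge ma_j$;
\item an element $b\in\cN$ with $b_i<mb_j$, in which $(b_i,b_j)$ has been replaced by $(mb_j,b_i/m)$;
\item $c+\theta e_i$, where $\theta>0$, the point $c$ is in the convex hull of $\cN$, and $c_i=mc_j$.
\end{enumerate}

To see this, note that $\tau=my_i+y_j$ and the functions $\sigma_a=a_j\tau+\sum_{l\ne i,j}a_ly_l$ are constant on each chord. On a chord, $y_i$ has the upper bounds $\tau/m$ and $(1-\sigma_a)/\mu$, where $\mu=a_i-ma_j>0$. It has the lower bounds $0$ and $(\sigma_b-1)/\nu$, where $\nu=mb_j-b_i>0$. The remaining inequalities depend only on the line and are unchanged. The shaken chord is given by $y_i>0$ and by requiring $y_i$ to be less than every difference between an upper and a lower bound. The pair $(\tau/m,0)$ gives $y_j>0$. The pairs $((1-\sigma_a)/\mu,0)$ give type (1), and the pairs $(\tau/m,(\sigma_b-1)/\nu)$ give type (2). The other pairs give type (3), with $c=(\nu a+\mu b)/(\mu+\nu)$ and $\theta=\mu\nu/(\mu+\nu)$. This proves the claim.

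In particular, if $m=1$, every $a\in\cN'$ has $a_i\ge a_j$, and there is $c$ in the convex hull of $\cN$ with $a_i\ge c_i$ and $a_l=c_l$ for $l\ne i,j$. Also, $S_{ij}^1$ preserves the inequality $y_1+\dots+y_d<d$.

Apply $S_{12}^1,\dots,S_{1d}^1$. Then all $a\in\cN$ satisfy $a_1\ge a_j$ for every $j$. Discard the redundant inequalities. Each remaining one is an equality at some point of the closure of the body, so $a_1\ge1/d$. Next apply $S_{23}^1,\dots,S_{2d}^1$. Now all $a\in\cN$ satisfy
$$1/d\le a_1\le C_2,\qquad a_2\ge a_j\quad(j\ge3).$$
The upper bound on $a_1$ holds because the body lies in $(0,1/a_1)\times(0,d)^{d-1}$ and has volume at least $1/C_1$.

Finally apply $S_{12}^n$, and call the result $K'$. Along a chord $y_2$ varies by at most $d$, and $ny_1+y_2+\dots+y_d$ is constant. So on $K'$ we have
$$y_1<d/n,\qquad y_j<d\quad(j\ge3),\qquad y_2+\dots+y_d<nd.$$
The vectors of types (2) and (3) have second coordinate at least $1/(nd)$. An irredundant vector $a$ of type (1) satisfies, at some point $y$ of the closure of $K'$,
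$$1=\langle a,y\rangle\le C_2d/n+a_2\,nd\le 1/2+a_2\,nd .$$
Hence $K'$ is defined by vectors with $a_2\ge1/(2nd)$. By the volume argument, all their coordinates are at most $C_1(nd)^{d-1}$. The function $g(y')=\min_a(1-\langle a',y'\rangle)/a_2$ has the required properties.
\end{proof}

\subsection{Filling the region under the graph}
We keep the notation of Lemma~\ref{graph}. Let $0<\delta<1/n$, and let $\cQ$ be the set of the open cubes of the grid $\delta\ZZ^{d-1}$ which meet $B$. Then
\begin{equation}\label{count}
\#\cQ\le(d+1)^{d-1}n^{-1}\delta^{1-d}.
\end{equation}

\begin{lemma}\label{approx}
For $Q\in\cQ$ there are affine functions $\ell_Q$ and numbers $h_Q\ge0$ such that $0\le\ell_Q\le\max(g,0)\le\ell_Q+h_Q$ on $Q$, and $\sum_Qh_Q\le A'\delta^{3-d}$. Here $A'$ depends only on $d$ and $n$.
\end{lemma}

\begin{proof}
The implied constants depend on $d$ and $n$. Let $p$ be the center of $Q$, and let $\ell\ge g$ be an affine function with $\ell(p)=g(p)$. The function $\ell-g$ is convex and nonnegative, and $Q$ lies in the convex hull of the points $p\pm d\delta e_i$. Therefore on $Q$
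$$\ell-g\le H_Q:=\sum_{i\neq 2}\bigl(2g(p)-g(p+d\delta e_i)-g(p-d\delta e_i)\bigr).$$
Each summand is nonnegative and is $O(\delta)$. Along a row of cubes parallel to $e_i$, the $i$-th summands telescope, and their sum is at most $2d\cdot Ad\delta$. There are $O(\delta^{2-d})$ rows, so $\sum_QH_Q=O(\delta^{3-d})$.

If $\ell-H_Q\ge0$ on $Q$, take $\ell_Q=\ell-H_Q$ and $h_Q=H_Q$. Otherwise $g$ takes on $Q$ a positive value and a value less than $H_Q$, so $|g|\le\eta$ on $Q$ for some $\eta=O(\delta)$ independent of $Q$. In that case take $\ell_Q=0$ and $h_Q=\eta$. It remains to see that there are $O(\delta^{2-d})$ cubes of this second kind.

Consider a ray from the origin in the positive orthant, and let $R$ be the distance at which it leaves $B$. By concavity, at distance $s$ on this ray we have $|g|\ge g(0)\,|1-s/R|$. So $|g|\le\eta$ implies $|1-s/R|\le A\eta$. Hence the cubes of the second kind lie in a set of volume $O(\delta)$.
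\end{proof}

We now return to the coordinates $x$.

\begin{lemma}\label{column}
Let $q$ be a translate of $(0,r)^{d-1}$, let $\ell$ be an affine function which is nonnegative on $q$, and let $h\ge0$. If a body $G$ satisfies
$$\{x'\in q,\ 0<x_2<\ell(x')\}\subset G\subset\{x'\in q,\ 0<x_2<\ell(x')+h\},$$
then $\loss(G)\le C_0\Vol(G)/r+(h/r+d+1)E(r)$.
\end{lemma}

\begin{proof}
Let $p$ be a vertex of $q$ at which $\ell$ is minimal, and put $\xi_i=|x_i-p_i|$ for $i\ne2$. These are affine functions on $q$, and $\ell=\ell(p)+\sum\gamma_i\xi_i$ with $\gamma_i\ge0$. Put
$$\ell_0=r\lfloor\ell(p)/r\rfloor+\sum\lfloor\gamma_i\rfloor\xi_i,$$
so that $\ell-dr\le\ell_0\le\ell$ on $q$. Cut $G$ along the graph of $\ell_0$. After an integer shear, the upper part lies in the product of $q$ with an interval of length $h+dr$. By Lemma~\ref{cut} its loss is at most $(h/r+d+1)E(r)$.

The function $\ell_0$ is a sum of terms each equal to $r$ or to some $\xi_i$. Cut the lower part along the graphs of the partial sums. On the piece just above a partial sum $\ell_1$, put $\xi_2=x_2-\ell_1$. The change of coordinates from $x$ to $\xi$ has its linear part in $GL_d(\ZZ)$, and the piece becomes $(0,r)^d$ or $(0,r)^d\cap\{\xi_2<\xi_i\}$. The hyperplanes $\xi_i=\xi_j$ cut it into images of translates of $rT$ under $GL_d(\ZZ)$. Each of these has lattice volume $r^d$ and, by Lemma~\ref{simplex}, loss at most $C_0r^{d-1}$.
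\end{proof}

\subsection{Proof of Theorem~\ref{convex}}
For $d=1$ the theorem is Lemma~\ref{simplex}. Let $d\ge2$. Suppose first that $K$ is polyhedral, and take $K'$ as in Lemma~\ref{graph}. Put $r=\delta s_1$ and $P=s_2\cdots s_d$, so that $P\le C_1\vol(K)/w(K)$. In the coordinates $x$, each $Q\in\cQ$ is a box tiled by
$$J=r^{1-d}\,\delta^{d-1}\,Ps_1/s_2$$
cubes of side $r$. Cut $K'$ into the columns over these cubes. By Lemma~\ref{approx}, the columns over $Q$ satisfy the hypothesis of Lemma~\ref{column} with $h=s_2h_Q$. Using Lemmas~\ref{cut} and~\ref{shake}, the bound \eqref{count} and $s_1\le s_2$, we obtain
\begin{align*}
\loss(K)&\le \frac{C_0\Vol(K)}{r}+J\,E(r)\sum_{Q\in\cQ}\Bigl(\frac{s_2h_Q}{\delta s_1}+d+1\Bigr)\\
&\le\frac{C_0\Vol(K)}{\delta\,w(K)}+\Bigl(A'\delta+\frac{(d+1)^d}{n}\Bigr)P\,\frac{E(r)}{r^{d-1}}.
\end{align*}
Choose first $n$ and then $\delta$, in terms of $d$ alone, so that
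$$C_1\bigl(A'\delta+(d+1)^d/n\bigr)\le1/2\qquad\text{and}\qquad C_1\delta^d\le1.$$
The second condition gives $r^d\le\vol(K)$.

For $R>0$ let $\mu(R)=\sup_{0<t\le R}E(t)/t^{d-1}$. This number is finite, being at most $d!\,R$. We have shown that
\begin{equation}\label{contraction}
\loss(K)\le\Bigl(C_3+\frac{\mu(R)}2\Bigr)\frac{\vol(K)}{w(K)}\qquad\text{whenever }\vol(K)\le R^d .
\end{equation}
This extends to all nonempty bodies, since $\beta$ is nondecreasing and $K$ contains polyhedral bodies whose volumes and widths tend to those of $K$. Apply \eqref{contraction} to the bodies contained in cubes of side $t\le R$. By \eqref{cube} we get $\mu(R)\le C_3+\mu(R)/2$. So $\mu(R)\le2C_3$ for all $R$, and \eqref{contraction} proves the theorem.\qed

\subsection{Proof of Theorems~\ref{main} and~\ref{mainci}}
Let $\lambda_0=\min_j\lambda_j$. Apply Theorem~\ref{convex} to the interior of $\lambda_0\Delta$, which has width $W$, and to the ratios $\lambda_j/\lambda_0$. We get real Laurent polynomials $f_j$ with exponents in $\lambda_j\Delta$ such that
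$$\rho(V(f))\ge(1-C/W)\Lambda\Vol(\Delta).$$
By Lemma~\ref{rank} this inequality survives a small generic real perturbation, after which $f_j$ has Newton polytope $\lambda_j\Delta$ and the zero set $Y$ is nondegenerate. Then $V(f)=Y\cap\RR_{>0}^d$ is open in $\RR Y$. Lemma~\ref{rank}(1) gives the lower bounds of Theorem~\ref{mainci}, and Lemma~\ref{betti} gives the upper bound. Together they imply $b_*(\RR Y)\ge(1-2C/W)\,b_*(Y)$, which for $k=\lambda_1=1$ is Theorem~\ref{main}.\qed

\section{Wide Newton polytopes without maximal hypersurfaces}\label{without}

Let $G$ be the group generated by the complex conjugation $\sigma$ of a real projective variety $Y$, possibly singular. We use two standard consequences of the Borel spectral sequence and the localization theorem \cite[Chapter VII]{Bre}. First, $Y$ is maximal if and only if $H_G^*(Y)\to H^*(Y)$ is onto. Second,
\begin{equation}\label{swan}
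\df(Y)\ge2\rk\bigl(1+\sigma^*:H^*(Y)\to H^*(Y)\bigr).
\end{equation}

\subsection{Proof of Proposition~\ref{nomultiple}}
Hower \cite{How} found a $6$-dimensional projective toric variety $X_P$ which is not maximal. Let $m=d-6\ge14$, and let $\Delta$ be the product of the polytope $P$ with the standard $m$-simplex. Then $X=X_\Delta$ is $X_P\times\PP^m$. Let $Z$ be a real hypersurface with Newton polytope $\lambda\Delta$.

The fibers of $X\setminus Z\to X_P$ are empty, or nonsingular and affine of dimension $m$. Their cohomology with compact supports vanishes in degrees less than $m$. Hence $H^i(X,Z)=0$, and therefore $H^i_G(X,Z)=0$, for $i<m$. So in degrees at most $12$ the restriction from $X$ to $Z$ is an isomorphism, both in ordinary and in equivariant cohomology. If $Z$ were maximal, $H^i_G(X)\to H^i(X)$ would be onto for $i\le12$. The same would hold for $X_P$, which is an equivariant retract of $X$. As $X_P$ has no cohomology above degree $12$, it would be maximal.\qed

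\subsection{Proof of Proposition~\ref{threehalves}}
The idea is to place many empty tetrahedra, of the kind used in \cite[Section 4]{Ber}, among the faces of codimension two. Call an edge of a $3$-dimensional polytope \emph{even} if the primitive inner normals of the two adjacent facets are congruent modulo $2$. In this subsection $c$ denotes positive absolute constants.

\begin{lemma}\label{edges}
For large even $N$ there is a $3$-dimensional polytope $B$ with $N\le w(B)\le4N$ and $\Vol(B)\le CN^3$, which has at least $cN^{3/2}$ pairwise disjoint primitive even edges.
\end{lemma}

\begin{proof}
By a theorem of B\'ar\'any and Larman \cite{BL}, the convex hull $B_0$ of the integer points in the ball of radius $N$ about $0\in\RR^3$ has $v\ge cN^{3/2}$ vertices. Take a maximal family of disjoint edges, say $m$ of them. Each of the other $v-2m$ vertices has at least three neighbors, all on these edges. A bipartite planar graph on $v$ vertices has at most $2v$ edges, so $3(v-2m)\le2v$ and $m\ge v/6$.

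Choose a primitive lattice segment in each of the $m$ edges. Let $B$ be the convex hull of these segments and of the points $\pm(N/2)e_i$, which are interior to $B_0$. The segments are disjoint edges of $B$.

Suppose that one of them is not even, and let $n_1,n_2$ be the two normals. Choose $q\in\ZZ^3$ with $n_1(q)$ and $n_2(q)$ odd. For the lattice $\ZZ^3+\ZZ q/2$ the edge is still primitive. The primitive normals become $2n_1$ and $2n_2$, and $n_1-n_2$ lies in the new dual lattice, so the edge becomes even. There are seven lattices containing $\ZZ^3$ with index two. Hence for one of them, or for $\ZZ^3$ itself, at least $m/8$ of the segments are primitive and even. We use this lattice. Its dual lies between $2\ZZ^3$ and $\ZZ^3$, which gives the bounds on the width.
\end{proof}

Let $[p_i,p_i']$, $1\le i\le n$, be these edges. Let $R\ge2N$ be even, and put $u=(R,1)$ and $v=(-1,R)$. Define $\Delta\subset\RR^3\times\RR^2$ as the convex hull of $B\times\{0\}$ and of the points $(p_i,u)$ and $(p_i',v)$. It projects onto $B$, and $\Vol(\Delta)\le CN^3R^2$. A nonzero integer form has width at least $w(B)$ on $\Delta$ if it is nonzero on $\RR^3$, and at least $R/\sqrt2$ otherwise. So $N\le w(\Delta)\le4N$.

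The face $F_i$ of $\Delta$ over $[p_i,p_i']$ is a tetrahedron of odd lattice volume $R^2+1$, whose only integer points are its vertices. In particular $\Vol(\Delta)\to\infty$ with $R$. The two facets containing $F_i$ are preimages of facets of $B$. Since the edge is even, the singularity of $X_\Delta$ transversal to $O_{F_i}$ is the cone over a lens space with fundamental group of even order.

Let $Z$ be a nondegenerate real hypersurface with Newton polytope $\Delta$. We may assume that it is generic. Put $\Sigma_i=Z\cap O_{F_i}$ and $\Sigma=\bigcup\Sigma_i$, and let $I$ be the image of $H^2_c(\Sigma)\to H^2(\Sigma)$.

\begin{lemma}\label{characters}
The rank of $1+\sigma^*$ on $I$ is at least $nR^2/2$.
\end{lemma}

\begin{proof}
The surface $\Sigma_i\subset(\CC^*)^2\times\CC^*$ has an equation $a_0+a_1z^u+a_2t+a_3tz^v=0$ with nonzero real coefficients. The map $(z^u,t,tz^v)$ makes it an unramified Galois covering of the complement of four general lines in a plane. The group $\Gamma=\{\zeta:\zeta^u=\zeta^v=1\}$ of the covering has order $R^2+1$. As $u$ and $v$ are primitive, the monodromy around each line generates $\Gamma$.

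Extend the coefficients to the algebraic closure of $\ZZ_2$, and decompose the cohomology according to the characters $\chi$ of $\Gamma$. For $\chi\ne1$ the corresponding local system has nontrivial monodromy around every line. Its cohomology with compact supports therefore maps isomorphically onto its cohomology. The base is affine with Euler characteristic $1$, so both are one-dimensional and lie in degree $2$. Conjugation inverts the elements of $\Gamma$, and hence exchanges the summands of $\chi$ and $\chi^{-1}\ne\chi$. Each $\Sigma_i$ thus contributes at least $R^2/2$ to the rank.
\end{proof}

Let $X''\subset X_\Delta$ be the union of the orbits of codimension at most one, and put $Z''=Z\cap X''$ and $Z'=Z''\cup\Sigma$. Then $Z'$ is open in $Z$ and $\Sigma$ is closed in $Z'$. By the Lefschetz theorem $b_3(Z'')=b_3(X'')$. This number is bounded in terms of the number of facets of $\Delta$, hence independently of $R$.

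Along $\Sigma$, the space $Z'$ is locally the product of $\Sigma$ with the cone over the lens space. So the local cohomology sheaves $\mathcal H^q_\Sigma$ vanish for $q<2$, and are constant of rank one for $q=2,3$. The lowest one gives a canonical morphism $(\ZZ_2)_\Sigma[-2]\to(\ZZ_2)_{Z'}$ in the derived category of $Z'$. It induces a map
$$\gamma:H^2(\Sigma)\to H^4_\Sigma(Z')\to H^4(Z')$$
which commutes with $\sigma^*$. The kernel of the first arrow is a quotient of $H^0(\Sigma,\mathcal H^3_\Sigma)$, and that of the second is a quotient of $H^3(Z'')$. So $\dim\ker\gamma\le n+b_3(Z'')$.

The same morphism acts on cohomology with compact supports. Hence $\gamma(I)$ lies in the image of $H^4_c(Z')\to H^4(Z')$, a map which factors through $H^4(Z)$. Thus $\gamma(I)$ is a subquotient of the $G$-module $H^4(Z)$. By \eqref{swan} and Lemma~\ref{characters},
$$\df(Z)\ge nR^2-2n-2b_3(Z'')\ge cN^{3/2}R^2$$
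for all $R$ large in terms of $N$. Since $b_*(Z)\le CN^3R^2$ by Lemma~\ref{betti}, the proposition follows.\qed

\section{Almost maximal hypersurfaces in arbitrary varieties}\label{arbitrary}

\subsection{Newton--Okounkov bodies}
Let $V=Y_0\supset Y_1\supset\dots\supset Y_d$ be a flag of nonsingular connected projective varieties, with $\dim Y_i=d-i$. Choose local coordinates at the point $Y_d$ such that $Y_i=\{z_1=\dots=z_i=0\}$. For a nonzero section $s$ of a line bundle, let $\nu(s)$ be the lexicographically least exponent of its Taylor series. This extends additively to effective $\QQ$-divisors. The Newton--Okounkov body of a big $\QQ$-divisor $M$ is the closure of the set of the $\nu(D)$ with $0\le D\sim_\QQ M$. Let $O(M)$ be its interior.

By \cite[Theorems A and B]{LM}, $O(M)$ is a body, $\Vol(O(M))=M^d$ if $M$ is nef, and a point of $O(M)$ stays in $O(M)$ under small perturbations of the numerical class of $M$. Taking convex combinations of divisors, one sees that every rational point of $O(M)$ is of the form $\nu(D)$.

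The next lemma is an application of the usual extension argument for adjoint bundles; see \cite[Chapter 9]{Laz}, also for multiplier ideals $\cJ(D)$.

\begin{lemma}\label{adjoint}
Let $M$ be a big line bundle on $V$ and $\alpha\in O(M)\cap\ZZ^d$. Then $K_V+M$ has a section $s$ with $\nu(s)=\alpha-\one$.
\end{lemma}

\begin{proof}
Choose a small ample $\QQ$-divisor $A_0$ with $\alpha\in O(M-A_0)$. For a rational $\eta\in(0,1)$ put $A_i=(A_{i-1}-\eta Y_i)|_{Y_i}$. If $\eta$ is small, then each $A_{i-1}-\eta Y_i$ is ample on $Y_{i-1}$, and there is an effective $D\sim_\QQ M-A_0$ with $\nu(D)=\alpha-\eta\one$. From these two properties we deduce, by induction on $d$, that $s$ can be found among the sections of $(K_V+M)\otimes\cJ(D)$. The case $d=0$ is trivial.

Put $Y=Y_1$, and write $D=(\alpha_1-\eta)Y+D'$ and $M'=M-\alpha_1Y$. The support of $D'$ does not contain $Y$, and $M'-D'\sim_\QQ A_0-\eta Y$ is ample. By induction, $(K_Y+M'|_Y)\otimes\cJ(D'|_Y)$ has a section $s'$ with valuation $(\alpha_2-1,\dots,\alpha_d-1)$.

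Let $\mu:\widetilde V\to V$ be a log resolution of $Y+D'$, let $\widetilde Y$ be the strict transform of $Y$, and put $F=K_{\widetilde V}+\mu^*M'-\lfloor\mu^*D'\rfloor$. Then $s'$ is a section of $(F+\widetilde Y)|_{\widetilde Y}$. The Kawamata--Viehweg theorem gives $H^1(\widetilde V,F)=0$, so $s'$ extends to a section of
$$F+\widetilde Y=K_{\widetilde V}+\mu^*M-\bigl(\alpha_1\mu^*Y+\lfloor\mu^*D'\rfloor-\widetilde Y\bigr).$$
The divisor in parentheses is at least $\alpha_1\mu^*Y+\lfloor\mu^*D'-\eta\mu^*Y\rfloor=\lfloor\mu^*D\rfloor$. So the extension defines a section $s$ of $(K_V+M)\otimes\cJ(D)$. It vanishes to order $\alpha_1-1$ along $Y$, with leading coefficient $s'$.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}
Let $\pi:V\to X$ be the blow-up of $x$. Take for $Y_1$ the exceptional divisor, and for $Y_2,\dots,Y_d$ real linear subspaces of it. The body $O=O(\pi^*L)$ has lattice volume $L^d$. For rational $0<t<\varepsilon=\varepsilon(L,x)$ the class $\pi^*L-tY_1$ is ample, so its large multiples restrict onto complete linear systems of $Y_1$. Hence, as in \cite{KL}, the closure of $O$ contains $\varepsilon$ times the primitive simplex with vertices $0,e_1,e_1+e_2,\dots,e_1+e_d$. Thus $w(O)\ge\varepsilon$. Theorem~\ref{convex}, with $k=\lambda_1=1$, gives a real polynomial $f=\sum c_\alpha z^\alpha$ supported in $O$ with
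$$\rho(V(f))\ge(1-C/\varepsilon)L^d.$$

We now degenerate sections to their initial monomials, as is done for Seshadri constants in \cite{Ito}. Choose the coordinates $z$, and a local trivialization of $K_V+\pi^*L$, to be real. For $\alpha\in O\cap\ZZ^d$, Lemma~\ref{adjoint} gives a section $s_\alpha$ with initial term $z^{\alpha-\one}$. Replacing it by its real part, we may assume that it is real. Choose integers $\xi_1\gg\dots\gg\xi_d>0$ such that $\langle\xi,b\rangle>\langle\xi,\alpha-\one\rangle$ for each of these finitely many $\alpha$ and every $b\in\NN^d$ lexicographically greater than $\alpha-\one$. Put
$$s_t=\sum_\alpha c_\alpha\,t^{-\langle\xi,\alpha-\one\rangle}s_\alpha .$$
As $t\to0^+$, the function $s_t(t^\xi z)$ tends to $f(z)/(z_1\cdots z_d)$ in $C^1$ on compact sets.

The sections of $K_V+\pi^*L$ are those of $K_X+L$. The positive orthant of our chart avoids $Y_1$, and so is an open subset of $\RR X$. By Lemma~\ref{rank}, for small $t$ the zero set $Z\subset X$ of $s_t$, and of every real section close to $s_t$, satisfies $b_*(\RR Z)\ge\rho(V(f))$.\qed

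\subsection{Proof of Proposition~\ref{sharp}}
The upper bound holds for every $X$ with a real point and every ample real $A$. Indeed, put $L=mA-K_X$. Then $\varepsilon(L,x)$ grows at least linearly in $m$, and $L^d=m^dA^d+O(m^{d-1})$. A nonsingular $Z\in|mA|$ has $b_*(Z)=m^dA^d+O(m^{d-1})$, by the Lefschetz theorem and the adjunction formula. Theorem~\ref{general} gives a nonsingular real $Z$ with $\df(Z)=O(m^{d-1})$.

For the lower bound, let $\Gamma$ be the plane quartic $x^4+y^4=z^4$. It has genus $3$, and its real part is one circle. Take $X=\Gamma\times\PP^{d-1}$ and $A=\mathcal O(1,1)$. Let $Z\in|mA|$ be nonsingular and real, with $m\ge2$. Since $mA$ generates $2$-jets, after a small real perturbation the projection $Z\to\Gamma$ has only nondegenerate critical points. Let $n$ be their number.

A regular fiber $F$ is a nonsingular hypersurface of degree $m$ in $\PP^{d-1}$. Both $b_*(F)$ and $(-1)^d\chi(F)$ are $m^{d-1}+O(m^{d-2})$. From $\chi(Z)=\chi(\Gamma)\chi(F)+(-1)^{d-1}n$ we get
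$$b_*(Z)\ge n+4m^{d-1}-O(m^{d-2}).$$
On the other hand, $\RR Z\to\RR\Gamma$ is a circle-valued Morse function with at most $n$ critical points. Cutting along a regular real fiber $\RR F$ gives
$$b_*(\RR Z)\le n+2b_*(\RR F)\le n+2m^{d-1}+O(m^{d-2}).$$
Therefore $\df(Z)\ge2m^{d-1}-O(m^{d-2})$.\qed

\end{document}
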